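\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Db}{{\rm D}^{\rm b}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{{\rm id}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\At}{{\rm At}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\HoH}{H\!H}
\newcommand{\ka}{\mathcal A}
\newcommand{\kb}{\mathcal B}
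\newcommand{\km}{\mathcal M}
\newcommand{\ko}{\mathcal O}
\newcommand{\kp}{\mathcal P}
\newcommand{\kq}{\mathcal Q}
\newcommand{\ku}{\mathcal U}
\newcommand{\kx}{\mathcal X}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\congpf}{\xrightarrow{\ \sim\ }}
\renewcommand{\cong}{\simeq}

\begin{document}

\title{The categorical Torelli problem for cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
The Kuznetsov component of a smooth cubic hypersurface of dimension $3c-2$ is a Calabi--Yau category of dimension $c$. For $c=2$ it does not always determine the cubic.

We prove that it does for all $c\geq3$, the first case being that of cubic sevenfolds. This settles the categorical Torelli problem for cubics. Moreover, every Fourier--Mukai equivalence between two such categories acts on primitive cohomology, up to sign, as a unique isomorphism of the cubics. The main step is a sharp rank inequality for Kronecker modules. It shows that a generic Artinian complete intersection of $N$ quadrics is determined by its $a$-th Veronese subring as soon as $N>2a$.
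\end{abstract}

\maketitle

\section{Introduction}

The derived category of a smooth cubic hypersurface $X\subset\PP^{n+1}$ is generated by $n-1$ line bundles together with their orthogonal complement, the \emph{Kuznetsov component}
$$\ka_X\coloneqq\langle\ko,\ko(1),\ldots,\ko(n-2)\rangle^\perp\subset\Db(X).$$
The categorical Torelli problem asks whether $X$ can be recovered from $\ka_X$. Its nature depends on the residue of $n+2$ modulo three. If the residue is not zero, then the Serre functor of $\ka_X$ remembers the hyperplane bundle. If $n+2=3c$, then the Serre functor is just the shift $[c]$, see \cite{KuzCY}. So $\ka_X$ behaves like a K3 surface for a cubic fourfold, like a Calabi--Yau threefold for a cubic sevenfold, and so on.

We work over $\CC$ unless stated otherwise. A linear exact equivalence $\ka_X\congpf\ka_{X'}$ is a \emph{FM-equivalence} if the composition $\Db(X)\to\ka_X\to\ka_{X'}\to\Db(X')$, where the first functor is the left adjoint of the inclusion, is a Fourier--Mukai transform.

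\subsection{} Let us recall what is known for $n\geq3$.
\smallskip

-- \emph{If $3\nmid n+2$, then $\ka_X$ determines $X$.} For threefolds this is due to Bernardara, Macr\`i, Mehrotra, and Stellari \cite{BMMS}. Higher dimensions are covered by work of Pirozhkov \cite{Pir} and of Lin and Zhang \cite{LZ1}.
\smallskip

-- \emph{The category $\ka_X$ together with the autoequivalence induced by $\ko(1)$ determines $X$.} This was shown for $n\geq4$ by Huybrechts and Rennemo \cite{HR}.
\smallskip

-- \emph{For $n=4$ the category $\ka_X$ determines the very general $X$, but not every $X$.} See Huybrechts \cite{Huy} for the first assertion and Pertusi \cite{Per} for the second.
\smallskip

-- \emph{For $n=7,10,13,\ldots$ the category $\ka_X$ determines $X$ up to finitely many possibilities, whose number is bounded in terms of $n$.} This is a recent theorem of Lin and Zhang \cite[Thm.\ 1.3]{LZ2}. They also record an observation of Wu that there is only one possibility when the equation of $X$ is a sum of two forms in disjoint sets of variables.
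\smallskip

For hypersurfaces of sufficiently large degree, Lin and Zhang deduce the categorical Torelli theorem from Voisin's generic Torelli theorem \cite{VoiSch}. The Calabi--Yau cases of low degree, and cubic sevenfolds in particular, are left open in \cite[Sec.\ 1.4]{LZ2}.

\subsection{} We solve the problem for cubics in all the remaining dimensions.

\begin{thm}\label{thm:Torelli}
Let $n=3c-2$ with $c\geq3$, and let $X,X'\subset\PP^{n+1}$ be smooth cubics over a field $k$ of characteristic zero. There is a FM-equivalence $\ka_X\cong\ka_{X'}$ if and only if $X\cong X'$ over $k$.
\end{thm}

Together with the results recalled above, this gives the following.

\begin{cor}
Let $n\geq3$. Every smooth complex cubic of dimension $n$ is determined by its Kuznetsov component if and only if $n\ne4$.
\end{cor}

The isomorphism is canonically attached to the equivalence, which is the reason why the ground field plays no role. Write $\Phi^H$ for the action of a FM-equivalence $\Phi$ on cohomology, and $\Aut(\ka_X)$ for the group of FM-autoequivalences.

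\begin{thm}\label{thm:strong}
Let $n=3c-2$ with $c\geq3$, and let $X,X'\subset\PP^{n+1}$ be smooth cubics.

{\rm i)} For every FM-equivalence $\Phi\colon\ka_X\congpf\ka_{X'}$ there is a unique isomorphism $h\colon X\congpf X'$ such that $\Phi^H=\pm h_*$ on $H^n(X,\QQ)_\pr$.

{\rm ii)} The group $\Aut(\ka_X)$ preserves $H^n(X,\QQ)_\pr$, and its image in $\GL(H^n(X,\QQ)_\pr)$ is the finite group $\Aut(X)\times\{\pm1\}$.

{\rm iii)} The Chern character of every spherical object of $\ka_X$ is a polynomial in the hyperplane class.
\end{thm}

\subsection{} The difficulty is an algebraic one. The cubic is determined by its Jacobian ring $R=\bigoplus R_i$. However, for $3\mid n+2$ the Hodge theory of $X$ only involves the Veronese subring $\bigoplus R_{3i}$, so that Donagi's symmetrizer construction \cite{Don} cannot reach $R_1$. For a cubic sevenfold this subring amounts to a single cubic form in $84$ variables, the Yukawa coupling.

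Let $V$ be a vector space with basis $x_1,\ldots,x_N$. By a \emph{quadratic complete intersection} we mean a ring $R=\Sym(V)/J$, where $J$ is generated by a regular sequence of $N$ quadrics. These rings are parametrized by an open subset of the Grassmannian ${\rm Gr}(N,\Sym^2V)$. They include the Jacobian rings of all smooth cubics in $\PP^{N-1}$, and the Fermat cubic yields
$$R^\circ\coloneqq\CC[x_1,\ldots,x_N]/(x_1^2,\ldots,x_N^2).$$

\begin{thm}\label{thm:Veronese}
Let $a\geq2$ and $N\geq2a+1$. There is a Zariski open neighbourhood $\Omega$ of $R^\circ$ in the space of quadratic complete intersections with the following property. Let $R\in\Omega$, let $R'$ be any quadratic complete intersection in $N$ variables, and let
$$\alpha\colon R'_a\congpf R_a\quad\text{and}\quad\beta\colon R'_{2a}\congpf R_{2a}$$
be linear isomorphisms with $\beta(pq)=\alpha(p)\alpha(q)$ for all $p,q\in R'_a$. Then $\alpha$ and $\beta$ are induced by an isomorphism of graded rings $R'\cong R$.
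\end{thm}

The bound on $N$ is optimal. Indeed, for $N\leq2a$ the product $R_a\times R_a\to R_{2a}$ is either zero or a non-degenerate symmetric form, and so carries no information about $R$. Cubic fourfolds correspond to the borderline case $(a,N)=(3,6)$.

For $a=3$ the theorem shows that the polynomial structure on the Veronese subring is unique for the generic cubic of dimension $3c-2\geq7$. Uniqueness of this kind is expected by Voisin for hypersurfaces whose degree divides the number of variables \cite[Sec.\ 1.2]{VoiSch}, and she proved it for quintic threefolds \cite{VoiQuin}. By the argument of \cite[Sec.\ 1.1]{VoiSch}, it implies a positive answer to the Hodge theoretic \cite[Question 1.6]{LZ2} in degree three, but we shall not pass through this statement.

The proof of Theorem \ref{thm:Veronese} is by specialization to $R^\circ$. The obstacle is that $R'$ might degenerate badly as $R$ tends to $R^\circ$. We therefore retain of $R'$ only the tensor $R'_1\otimes R'_{a-1}\to R_a$ and one rank condition that it satisfies. In suitable Hermitian metrics these tensors stay in a compact set. Over $R^\circ$, the spectrum of the Kneser graphs gives a lower bound for the rank in question. The bound turns out to be attained, and by the multiplication of $R^\circ$ only. Estimating a rank by first rescaling a matrix and then comparing traces is a method used in incidence geometry, see \cite{BDWY,DGOS}.

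To get from generic cubics to all of them, we deform the kernel of the equivalence. For Kuznetsov components this technique goes back to Addington and Thomas \cite{AT} and to Huybrechts \cite[Sec.\ 5]{Huy}. The deformation statement needed here, and its use for spreading a generic Torelli theorem over the whole moduli space, are due to Lin and Zhang \cite[Thm.\ 1.7]{LZ2}. We include a proof in our situation.

\subsection{} The method has its limits. The open set $\Omega$ is not explicit, and we do not know whether Theorem \ref{thm:Veronese} holds for every $R$. The rank inequality uses that $R^\circ$ is spanned by squarefree monomials, so hypersurfaces of higher degree are not treated. Finally, we only consider equivalences of Fourier--Mukai type.

\subsection{} Section \ref{sec:Kron} proves the rank inequality and determines the case of equality. Section \ref{sec:rigid} contains two facts from commutative algebra: the multiplication tensor determines the ring, and it is rigid among tensors satisfying the rank condition. In Section \ref{sec:defo} we deform FM-equivalences. The three theorems are proved in Section \ref{sec:Proofs}.

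\section{Kronecker modules and Kneser graphs}\label{sec:Kron}

In this section and the next we fix $a\geq2$ and $N\geq2a+1$, and put
$$M\coloneqq\binom N{a-1},\qquad\tau\coloneqq a\binom Na=(N-a+1)M.$$
Recall that a quadratic complete intersection $R$ satisfies $\dim R_i=\binom Ni$ and is Gorenstein. Thus the pairings $R_i\times R_{N-i}\to R_N\cong\CC$ are perfect, and $R$ is an injective module over itself.

\subsection{} A \emph{Kronecker module} with values in a vector space $H$ will be a linear map
$$m\colon U\otimes\Gamma\to H,\qquad\dim U=N,\quad\dim\Gamma=M.$$
Two of them are isomorphic if they differ by isomorphisms of the spaces $U$ and $\Gamma$, with $H$ kept fixed. One calls $m$ \emph{stable} if
$$\frac{\dim U_1}N+\frac{\dim\Gamma_1}M<1$$
for all pairs of subspaces $(U_1,\Gamma_1)\ne(U,0),(0,\Gamma)$ with $m(U_1\otimes\Gamma_1)=0$. This is the usual stability of $m$, viewed as a representation $U\to\Gamma^\vee\otimes H$ of the Kronecker quiver.

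\begin{lem}\label{lem:stable}
For every quadratic complete intersection $R$ the multiplication
$$\mu_R\colon R_1\otimes R_{a-1}\to R_a$$
is a stable Kronecker module.
\end{lem}

\begin{proof}
Assume $U_1\cdot\Gamma_1=0$ with $k\coloneqq\dim U_1\geq1$. Then $\Gamma_1$ is orthogonal to $(U_1R)_{N-a+1}$, so $\dim\Gamma_1\leq\dim(R/U_1R)_{N-a+1}$. The ring $R/U_1R$ is Artinian and defined by quadrics in $N-k$ variables. It is therefore a quotient of a complete intersection of $N-k$ quadrics, which gives
$$\dim\Gamma_1\leq\binom{N-k}{N-a+1}.$$
For $k\geq a$ this says $\Gamma_1=0$. For $k\leq a-1$ it implies $\dim\Gamma_1\leq\binom{N-1}{a-2}=(a-1)M/N$, and we conclude by $k+a-1<N$.
\end{proof}

From now on $H$ comes with a basis $(x_S)$ indexed by the subsets $S\subset\{1,\ldots,N\}$ of size $a$. Write
$$m(u\otimes\gamma)=\sum\nolimits_S\langle m_S(u),\gamma\rangle\,x_S\quad\text{with}\quad m_S\colon U\to\Gamma^\vee.$$

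\begin{definition}
Suppose that $U$ and $\Gamma^\vee$ carry Hermitian metrics. Then $m$ is \emph{balanced} if
$$\sum\nolimits_Sm_S^*m_S=\frac\tau N\,\id_U\quad\text{and}\quad\sum\nolimits_Sm_Sm_S^*=\frac\tau M\,\id_{\Gamma^\vee}.$$
\end{definition}

By King's version of the Kempf--Ness theorem \cite[Sec.\ 6]{King}, for a stable $m$ there are metrics for which both sums are scalar. The two sums have the same trace, which can be rescaled to be $\tau$. Thus, once metrics on $U$ and $\Gamma^\vee$ are fixed, \emph{every stable Kronecker module is isomorphic to a balanced one}. Note that the balanced modules form a compact subset of $\Hom(U\otimes\Gamma,H)$.

\subsection{} Let $R$ be a quadratic complete intersection. To a Kronecker module $m$ with values in $R_a$ we attach the linear map
$$B_{R,m}\colon U\otimes R_a\to\Hom(\Gamma,R_{2a}),\qquad B_{R,m}(u\otimes p)(\gamma)\coloneqq m(u\otimes\gamma)\cdot p.$$
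Its rank only depends on the isomorphism class of $m$. For $m=\mu_R$ it is the composition of the surjection $R_1\otimes R_a\to R_{a+1}$ with the injection $R_{a+1}\to\Hom(R_{a-1},R_{2a})$. Hence
\begin{equation}\label{eqn:rankstd}
\rk B_{R,\mu_R}=\binom N{a+1}.
\end{equation}

For the rest of this section $R=R^\circ$. The monomials $x_S=\prod_{i\in S}x_i$ are declared to be an orthonormal basis of $R^\circ$.

\begin{ex}\label{ex:std}
For $m=\mu^\circ\coloneqq\mu_{R^\circ}$ one has $m_S(x_i)=x_{S\setminus i}^\vee$ if $i\in S$, and $m_S(x_i)=0$ otherwise. An index lies in $\binom{N-1}{a-1}=\tau/N$ of the sets $S$, and a set of size $a-1$ lies in $N-a+1=\tau/M$ of them. So $\mu^\circ$ is balanced.
\end{ex}

\begin{prop}\label{prop:rank}
Every balanced Kronecker module $m$ with values in $R^\circ_a$ satisfies
$$\rk B_{R^\circ,m}\geq\binom N{a+1},$$
and equality holds only if $m\cong\mu^\circ$.
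\end{prop}

We will use the spectrum of the Kneser graphs, see \cite[Sec.\ 9.4]{GR}. For $v\geq2r$ consider functions $g$ on the subsets of size $r$ of a set of size $v$, and the self-adjoint operator
$$(Ag)(D)\coloneqq\sum_{C\cap D=\emptyset}g(C).$$
The space of these functions is an orthogonal sum $W_0\oplus\cdots\oplus W_r$, and $A$ acts on $W_j$ by $(-1)^j\binom{v-r-j}{r-j}$. Here $W_0$ consists of the constants. For $r\geq1$, the functions $C\mapsto|C\cap\{i\}|$ form a basis of $W_0\oplus W_1$. Put
$$\theta_j\coloneqq\binom{N-a-j}{a-j},\qquad j=0,\ldots,a.$$
For $(v,r)=(N-2k,a-k)$ the eigenvalue on $W_j$ is $(-1)^j\theta_{k+j}$. Moreover, as $N>2a$,
\begin{equation}\label{eqn:theta}
\theta_0>\theta_1>\cdots>\theta_a=1\quad\text{and}\quad\frac{\theta_1}{\theta_0}=\frac a{N-a}.
\end{equation}

\begin{proof}[Proof of the inequality]
Operators on $U\otimes R^\circ_a$ will be written as block matrices with entries in $\End(U)$, and $\|\ \|$ is the Hilbert--Schmidt norm. Consider the positive semi-definite operators
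$$G\coloneqq(m_S^*m_T)_{S,T}\quad\text{and}\quad K\coloneqq B^*B,\quad\text{where }B\coloneqq B_{R^\circ,m}.$$
If $\underline m\colon U\otimes R^\circ_a\to\Gamma^\vee$ denotes the row $(m_S)_S$, then $G=\underline m^*\underline m$ and $\underline m\,\underline m^*=(N-a+1)\,\id$. So the only non-zero eigenvalue of $G$ is $N-a+1$, with multiplicity $M$. In particular,
\begin{equation}\label{eqn:normG}
\|G\|^2=(N-a+1)\,\tau.
\end{equation}

The block $K_{S',T'}$ is the sum of the $G_{S,T}$ over all pairs with $x_Sx_{S'}=x_Tx_{T'}\ne0$. To organize this sum, fix two disjoint sets $I,L$ of the same size $k\in\{0,\ldots,a\}$. Let $C$ and $D$ run through the subsets of size $a-k$ of the complement of $I\cup L$, and put $g_{I,L}(C)\coloneqq G_{C\cup I,C\cup L}$. Then
\begin{equation}\label{eqn:KG}
K_{D\cup L,D\cup I}=\sum_{C\cap D=\emptyset}G_{C\cup I,C\cup L}=(Ag_{I,L})(D).
\end{equation}
Every block of $G$ occurs exactly once as a value of one of the functions $g_{I,L}$, and every block of $K$ occurs exactly once on the left hand side of (\ref{eqn:KG}). The case $k=0$ shows that $\tr K=\theta_0\tau$.

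Now decompose the $\End(U)$-valued functions $g_{I,L}$ according to the spaces $W_j$. On each component $A$ acts by $\pm\theta_{k+j}$. This is at most $\theta_1$ in absolute value, with the single exception of the constant part of $g_{\emptyset,\emptyset}$. As $m$ is balanced, this constant is $\binom Na^{-1}\frac\tau N\id=\frac aN\id$, and it contributes $a\tau/N$ to $\|G\|^2$. Therefore,
\begin{equation}\label{eqn:ineq1}
\|K\|^2\leq\theta_1^2\,\|G\|^2+(\theta_0^2-\theta_1^2)\,\frac{a\tau}N.
\end{equation}
By (\ref{eqn:theta}) and (\ref{eqn:normG}), the right hand side equals
$$\theta_0^2\,\tau\,\frac{a^2(N-a+1)+a(N-2a)}{(N-a)^2}=\theta_0^2\,\tau\,\frac{a(a+1)}{N-a}.$$
The Cauchy--Schwarz inequality for the non-zero eigenvalues of $K$ now yields
\begin{equation}\label{eqn:ineq2}
\rk B=\rk K\geq\frac{(\tr K)^2}{\|K\|^2}\geq\frac{\tau(N-a)}{a(a+1)}=\binom N{a+1},
\end{equation}
as claimed.
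\end{proof}

\subsection{} The case of equality needs a trace computation. Let $F=(F_{ij})$ be an $N\times N$ matrix with entries in $\End(U)$. Define the operator $F^{[a]}$ on $U\otimes R_a^\circ$ by
$$F^{[a]}_{S,S}\coloneqq\sum_{i\in S}F_{ii},\qquad F^{[a]}_{C\cup i,C\cup j}\coloneqq F_{ij}\quad(|C|=a-1,\ i\ne j,\ i,j\notin C),$$
all other blocks being zero. Also define $\tilde F$ by $\tilde F_{ii}\coloneqq-F_{ii}$ and $\tilde F_{ij}\coloneqq F_{ji}$ for $i\ne j$. The operation $F\mapsto\tilde F$ is an involution with $\tr\tilde F^2=\tr F^2$. Finally, let $c_k\coloneqq\binom{N-3}{a-k}$, which is zero for $k>a$.

\begin{lem}\label{lem:traces}
Assume $\sum_iF_{ii}=\varepsilon\cdot\id_U$ with $\varepsilon=\pm1$. Then
\begin{align*}
\tr\,(F^{[a]})^2&=(c_1+c_2)\tr F^2+(c_2+c_3)N,\\
\tr\,(F^{[a]})^3&=c_1\tr F^3+c_2\tr\tilde F^3+3\varepsilon c_2\tr F^2+\varepsilon c_3N.
\end{align*}
\end{lem}

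\begin{proof}
Put $p_k\coloneqq\sum_i\tr F_{ii}^k$. The number of sets $S$ containing one, two, or three given indices is $c_1+2c_2+c_3$, $c_2+c_3$, and $c_3$, respectively. The number of sets $C$ of size $a-1$ avoiding two given indices is $c_1+c_2$. Hence
$$\tr\,(F^{[a]})^2=(c_1+c_2)(\tr F^2-p_2)+(c_1+2c_2+c_3)p_2+(c_2+c_3)(N-p_2),$$
which is the first formula.

For the second one introduce the following sums over pairwise distinct indices:
\begin{align*}
s&\coloneqq\sum\tr(F_{ij}F_{jl}F_{li}),&s'&\coloneqq\sum\tr(F_{ji}F_{lj}F_{il}),\\
t&\coloneqq\sum\tr(F_{ii}F_{ij}F_{ji}),&t'&\coloneqq\sum\tr(F_{jj}F_{ij}F_{ji}).
\end{align*}
Then $\tr F^3=s+3t+p_3$ and $\tr\tilde F^3=s'-3t'-p_3$. The trace of $(F^{[a]})^3$ is a sum over triples of sets, any two of which differ in at most one element. There are three kinds of triples.

If the three sets are distinct, they are of the form $C\cup i,C\cup j,C\cup l$ with $|C|=a-1$, or of the form $Y\setminus i,Y\setminus j,Y\setminus l$ with $|Y|=a+1$. These triples contribute $c_1s+c_2s'$.

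If exactly two of the sets coincide, use that for $i\ne j$ the sum of $F^{[a]}_{C\cup i,C\cup i}$ over all $C$ avoiding $i$ and $j$ is $c_1F_{ii}+c_2(\varepsilon-F_{jj})$. So these triples contribute
$$3c_1t-3c_2t'+3\varepsilon c_2(\tr F^2-p_2).$$

The triples of three equal sets contribute
\begin{multline*}
(c_1+2c_2+c_3)p_3+3(c_2+c_3)(\varepsilon p_2-p_3)+c_3(\varepsilon N-3\varepsilon p_2+2p_3)\\
=(c_1-c_2)p_3+3\varepsilon c_2p_2+\varepsilon c_3N.
\end{multline*}
Adding the three contributions gives the assertion.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:rank}]
Assume $\rk B=\binom N{a+1}$. Then (\ref{eqn:ineq1}) is an equality. Since $\theta_1>\theta_2$, all components of the functions $g_{I,L}$ with $k+j\geq2$ vanish. Explicitly, $g_{I,L}=0$ for $k\geq2$, the function $g_{I,L}$ is constant for $k=1$, and $g_{\emptyset,\emptyset}$ lies in $(W_0\oplus W_1)\otimes\End(U)$. This means that
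$$G=E^{[a]}$$
for a unique matrix $E=(E_{ij})$, which is self-adjoint because $G$ is. The first balancing condition gives $\sum E_{ii}=\id$. By (\ref{eqn:KG}) one has $K_{D\cup j,D\cup i}=\theta_1E_{ij}$ and $K_{S,S}=\theta_1\sum_{i\notin S}E_{ii}$, while all other blocks of $K$ vanish. In other words,
$$K=\theta_1\,(\id+\tilde E^{[a]}).$$

The first inequality in (\ref{eqn:ineq2}) is an equality as well. So $K$ has a single non-zero eigenvalue, of multiplicity $\binom N{a+1}$, and it is determined by $\tr K=\theta_0\tau$. Thus, the spectra of $E^{[a]}$ and of $\tilde E^{[a]}$ depend only on $a$ and $N$.

Apply Lemma \ref{lem:traces} to $E$ with $\varepsilon=1$ and to $\tilde E$ with $\varepsilon=-1$. It shows that
$$\tr E^2,\qquad c_1\tr E^3+c_2\tr\tilde E^3,\qquad c_2\tr E^3+c_1\tr\tilde E^3$$
depend only on $a$ and $N$. As $c_1/c_2=(N-a-1)/(a-1)>1$, the same is true of $\tr E^3$. By (\ref{eqn:rankstd}) and Example \ref{ex:std}, we may therefore compute $\tr E^2$ and $\tr E^3$ for $m=\mu^\circ$. In this case $E_{ij}=x_ix_j^*$, so that $E$ has rank one and trace $N$. Hence, for our $m$ as well,
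$$\tr E^2=N^2\quad\text{and}\quad\tr E^3=N^3.$$

The eigenvalues $\lambda$ of $E$ are real and satisfy $|\lambda|\leq N$ and $\sum\lambda^2(N-\lambda)=0$. So $E$ has exactly one non-zero eigenvalue, namely $N$, and it is simple. Consequently, $E_{ij}=e_ie_j^*$ for certain vectors $e_1,\ldots,e_N\in U$. They form an orthonormal basis, for $\sum e_ie_i^*=\id$ and $\dim U=N$. Under the isometry $U\cong R_1^\circ$, $e_i\mapsto x_i$, the operators $G$ of $m$ and of $\mu^\circ$ coincide. But $G=\underline m^*\underline m$ determines the surjection $\underline m$ up to an isometry of its target. Hence $m\cong\mu^\circ$.
\end{proof}

\section{Reconstruction and rigidity}\label{sec:rigid}

\subsection{} We first check that nothing is lost by passing from a ring $R$ to the Kronecker module $\mu_R$. This is a variant of the symmetrizer lemma \cite{Don}.

\begin{lem}\label{lem:symm}
Let $R$ and $R'$ be quadratic complete intersections in $N$ variables and let $\alpha\colon R'_a\congpf R_a$ be a linear isomorphism. If the Kronecker modules $\alpha\circ\mu_{R'}$ and $\mu_R$ are isomorphic, then $\alpha$ is induced by an isomorphism of graded rings $R'\cong R$.
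\end{lem}

\begin{proof}
Use the given isomorphism to identify $R'_1=R_1=V$, so that $R$ and $R'$ are quotients of $\Sym(V)$ by ideals $J$ and $J'$. Let $\psi_a\colon\Sym^aV\to R_a$ be the map induced by $\alpha$. By assumption, there is a linear map $\psi_{a-1}\colon\Sym^{a-1}V\to R_{a-1}$ with $\psi_a(uw)=u\,\psi_{a-1}(w)$ for all $u\in V$ and $w\in\Sym^{a-1}V$.

We construct, by descending induction, linear maps $\psi_k\colon\Sym^kV\to R_k$ for $k\geq 0$ with $\psi_{k+1}(uw)=u\,\psi_k(w)$. Suppose $\psi_k$ has been found, with $1\leq k\leq a-1$. For $w\in\Sym^{k-1}V$ one has $u\,\psi_k(vw)=v\,\psi_k(uw)$. So $v\mapsto\psi_k(vw)$ is a cocycle in the middle of
$$R_{k-1}\to\Hom(V,R_k)\to\Hom\Bigl(\bigwedge\nolimits^2V,R_{k+1}\Bigr).$$
This is a part of the Koszul complex, and its cohomology is the part of degree $N+k-1$ of $\Tor_{N-1}^{\Sym(V)}(R,\CC)$. The latter group is $\bigwedge^{N-1}J_2$, placed in degree $2N-2>N+k-1$. Hence there is an element $\psi_{k-1}(w)\in R_{k-1}$ with $\psi_k(vw)=v\,\psi_{k-1}(w)$ for all $v$. It is unique, and so linear in $w$, because the socle of $R$ is $R_N$.

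It follows that $\psi_a$ is $\lambda\coloneqq\psi_0(1)$ times the natural projection. Then $\lambda\ne0$ and $J'_a=J_a$. As both socles lie in degree $N$, one has $J_2=\{q\mid q\cdot\Sym^{a-2}V\subset J_a\}$, and likewise for $J'$. Thus $J=J'$, and $\alpha$ is induced by multiplication on $V$ with an $a$-th root of $\lambda$.
\end{proof}

\subsection{} Next we show that, to first order, every deformation of $\mu^\circ$ which preserves the rank condition is trivial. For generic hypersurfaces of degree at least six, a rigidity statement in the same spirit is proved by other means in \cite[Sec.\ 1.2]{VoiSch}.

\begin{prop}\label{prop:rigid}
Let $R=R^\circ$ and $B\coloneqq B_{R,\mu^\circ}$. Assume that $w\colon R_1\otimes R_{a-1}\to R_a$ satisfies
$$B_{R,w}(\ker B)\subset{\rm im}\,B.$$
Then there are $b\in\End(R_{a-1})$ and $b'\in\End(R_1)$ with $w(u\otimes\gamma)=u\,b(\gamma)+b'(u)\,\gamma$. In other words, $w$ is tangent to the orbit of $\mu^\circ$ under $\GL(R_1)\times\GL(R_{a-1})$.
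\end{prop}

\begin{proof}
Consider the free $R$-module $F\coloneqq\Hom_\CC(R_{a-1},R)$, graded by $F_s=\Hom(R_{a-1},R_{a-1+s})$, and the homomorphism $\iota\colon R\to F$ given by multiplication. Put $e\coloneqq N-a+1$, so that $e\geq a+2$. The socle of $F$ is $F_e$, and the image of $\iota$ is $\bar R\cong R/R_{>e}$. Let $\bar F\coloneqq F/\bar R$.

The minimal free resolution of $\CC$ over $R$ is the tensor product of the resolutions over the rings $\CC[x_i]/(x_i^2)$. In particular, its $i$-th term is generated in degree $i$. For a graded module $L$, the group $\Ext^i_R(\CC,L)_s$ therefore only depends on $L/L_{>s+i+1}$. As $R$ is self-injective, we find
$$\Ext^i_R(\CC,\bar R)_s=\Ext^i_R(\CC,R)_s=0\quad\text{for }i\geq1\text{ and }s+i+1\leq e.$$
Since also $\Ext^1_R(\CC,F)=0$, the long exact sequence for $0\to\bar R\to F\to\bar F\to0$ gives
\begin{equation}\label{eqn:vanish}
\Hom_R(\CC,\bar F)_s=0\ \text{ for }s\leq a,\qquad\Ext^1_R(\CC,\bar F)_0=0.
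\end{equation}

View $w$ as a map $R_1\to F_1$ and let $\bar w\colon R_1\to\bar F_1$ be the induced map. The image of $B$ is $\bar R_{a+1}\subset F_{a+1}$. So the assumption says that $\sum p_i\bar w(u_i)=0$ whenever $u_i\in R_1$ and $p_i\in R_a$ satisfy $\sum p_iu_i=0$.

Let $\sum\ell_iu_i=0$ be a relation with $\ell_i\in R_1$. Taking $p_i=q\ell_i$ with $q\in R_{a-1}$ shows that $z\coloneqq\sum\ell_i\bar w(u_i)\in\bar F_2$ is annihilated by $R_{a-1}$. If $z$ were non-zero, some multiple of it would be a non-zero socle element of degree at most $a$. This contradicts (\ref{eqn:vanish}), so $z=0$.

The maximal ideal $\mathfrak m\subset R$ is generated by $R_1$ with linear relations only. Hence $\bar w$ extends to a homomorphism $\mathfrak m\to\bar F$ of degree zero and, by (\ref{eqn:vanish}) again, further to $R\to\bar F$. Let $b\in F_0=\End(R_{a-1})$ lift the image of $1$. Then $w(u)-u\,b=\iota(b'(u))$ for a linear map $b'\colon R_1\to R_1$.
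\end{proof}

\section{Deformation theory}\label{sec:defo}

From now on $n=3c-2$ with $c\geq3$, and $N=n+2$. Let $\ku\subset\Sym^3V$ be the open set of forms defining smooth cubics, and let $\kx\to\ku$ be the universal family.

\subsection{} Let $X$ be a smooth cubic with Jacobian ring $R$. By Griffiths' residue theory, see \cite[Ch.\ 6]{VoiBook}, the non-zero pieces of the primitive Hodge decomposition are
\begin{equation}\label{eqn:Griffiths}
\mathsf H_i(X)\coloneqq H^{2c-1-i,\,c-1+i}(X)_\pr\cong R_{3i},\qquad i=0,\ldots,c.
\end{equation}
Note that $\mathsf H_i(X)$ is of type $(p,q)$ with $p-q=c-2i$. The Kodaira--Spencer map $\Sym^3V\to H^1(X,T_X)$ induces an isomorphism $R_3\cong H^1(X,T_X)$. Under these identifications, the contraction
\begin{equation}\label{eqn:IVHS}
H^1(X,T_X)\times\mathsf H_i(X)\to\mathsf H_{i+1}(X)
\end{equation}
is the product $R_3\times R_{3i}\to R_{3i+3}$, up to a non-zero constant depending only on $n$ and $i$. In particular,
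\begin{equation}\label{eqn:H1T}
H^1(X,T_X)\congpf\Hom(\mathsf H_0(X),\mathsf H_1(X)).
\end{equation}

We also need three standard facts.

\begin{lem}\label{lem:standard}
{\rm i)} For very general $X$, all endomorphisms of the Hodge structure $H^n(X,\QQ)_\pr$ are scalar. In particular, it admits no non-zero morphism to a Tate Hodge structure.

{\rm ii)} An automorphism of a smooth cubic $X$ which acts by the same scalar on $\mathsf H_0(X)$ and $\mathsf H_1(X)$ is the identity.

{\rm iii)} For two families $(X_t)$ and $(X'_t)$ of smooth cubics in $\PP^{n+1}$ over a variety $T$, the projection
$$\{(t,h)\in T\times\PGL_N\mid h(X_t)=X'_t\}\to T$$
is finite.
\end{lem}

\begin{proof}
The Hodge endomorphisms of a very general fibre commute with a subgroup of finite index of the monodromy group. The latter is Zariski dense in the orthogonal or symplectic group \cite{Bea}, which proves i).

An automorphism as in ii) acts trivially on $H^1(X,T_X)$ by (\ref{eqn:H1T}). Being of finite order, it acts trivially on the base of the universal deformation of $X$, and so extends to all nearby cubics. But the generic cubic has no non-trivial automorphisms \cite{MM}.

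Finally, smooth cubics are stable for the action of $\PGL_N$, and the action on the stable locus is proper \cite[Prop.\ 4.2, Cor.\ 2.5]{MFK}. So the projection in iii) is proper and affine.
\end{proof}

\subsection{} Fix a FM-equivalence $\Phi\colon\ka_X\congpf\ka_{X'}$, and let $\kp\in\Db(X\times X')$ be a kernel of the induced functor $\Db(X)\to\Db(X')$. The right adjoint of this functor has kernel $\kq\coloneqq\kp^\vee\otimes\omega_X[n]$. The Mukai vectors $\ch(\ )\sqrt{\rm td}$ of $\kp$ and $\kq$ define maps
$$\Phi^H=\Phi_\kp^H\colon H^*(X,\QQ)\to H^*(X',\QQ)\quad\text{and}\quad\Phi^H_\kq\colon H^*(X',\QQ)\to H^*(X,\QQ).$$
They preserve the difference $p-q$ of Hodge types, see \cite[Sec.\ 5.2]{HuyFM}.

The cohomology of a cubic is the orthogonal sum of $H^n_\pr$ and the span of the powers of the hyperplane class, and the latter contains the Todd class. So the component of $\Phi^H_\kp$ that maps $H^n(X,\QQ)_\pr$ to $H^n(X',\QQ)_\pr$ is given by the corresponding K\"unneth component of $\ch_n(\kp)$. It is a morphism of Hodge structures, which we denote by $\varphi_\kp$. The formula for $\kq$ shows that $\varphi_\kq$ is the adjoint of $\varphi_\kp$ with respect to the intersection forms.

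\begin{lem}\label{lem:Ext}
{\rm i)} The composition $\Phi_\kq^H\circ\Phi_\kp^H$ is the identity on $H^n(X,\QQ)_\pr$.

{\rm ii)} One has $\Ext^j(\kp,\kp)=0$ for $j<0$, and $\dim\Ext^2(\kp,\kp)=\binom N3$.
\end{lem}

\begin{proof}
The projection $\Db(X)\to\ka_X\subset\Db(X)$ is a composition of mutations in line bundles. It has a kernel $\kp_X$, which comes with a map $\ko_\Delta\to\kp_X$ whose cone is built from objects $\ko(i)\boxtimes\ko(j)$. In particular, $\kp_X$ acts as the identity on $H^n(X,\QQ)_\pr$.

As $\Phi$ is an equivalence, the functor with kernel $\kq\circ\kp$ takes values in $\ka_X$, and the functor defined by the cone of the unit $\ko_\Delta\to\kq\circ\kp$ takes values in ${}^\perp\!\ka_X$. These properties characterize the decomposition of $\ko_\Delta$ with respect to $\langle\Db(X)\boxtimes\ka_X,\Db(X)\boxtimes{}^\perp\!\ka_X\rangle$. Hence $\kq\circ\kp\cong\kp_X$, which proves i). Furthermore,
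$$\Ext^j(\kp,\kp)\cong\Ext^j(\ko_\Delta,\kp_X)\cong\Ext^j(\kp_X,\kp_X)\cong\HoH^j(\ka_X),$$
where the last isomorphism is proved in \cite{KuzHH}.

Since $\ka_X$ is Calabi--Yau of dimension $c$, one has $\HoH^j(\ka_X)\cong\HoH_{j-c}(\ka_X)$, see \cite[Prop.\ 5.3]{KuzCY}. Hochschild homology is additive \cite{KuzHH}, and exceptional objects only contribute in degree zero. So for $j\ne c$ this group is isomorphic to $\bigoplus_{p-q=c-j}H^{p,q}(X)$. By (\ref{eqn:Griffiths}), it vanishes for $j<0$ and equals $\mathsf H_1(X)\cong R_3$ for $j=2$. Here we use $c\geq3$.
\end{proof}

\begin{lem}\label{lem:obs}
Contraction with the Atiyah class defines an isomorphism
$$H^1(X',T_{X'})\congpf\Ext^2(\kp,\kp),\qquad\kappa\mapsto\kappa\circ\At(\kp).$$
\end{lem}

\begin{proof}
Both sides have dimension $\binom N3$, so it suffices to prove injectivity. The semiregularity map sends $\kappa\circ\At(\kp)$ to the contraction of $\ch(\kp)$ with $\kappa$, up to signs \cite[Sec.\ 4]{BF}. So if $\kappa\circ\At(\kp)=0$, then $1\otimes\kappa$ annihilates all K\"unneth components of $\ch(\kp)$ in Hodge cohomology. In particular, $\kappa$ annihilates the image of $\varphi_\kp$.

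The line $\mathsf H_0$ is the only piece of the cohomology of a cubic with $p-q=c$. By Lemma \ref{lem:Ext}, i), we thus have $\varphi_\kp(\mathsf H_0(X))=\mathsf H_0(X')$. Hence $\kappa$ annihilates $\mathsf H_0(X')$, and $\kappa=0$ by (\ref{eqn:H1T}).
\end{proof}

\subsection{} The first assertion below is a case of \cite[Thm.\ 1.7]{LZ2}. In contrast to the situation for cubic fourfolds \cite[Thm.\ 5.1]{Huy}, no Hodge theoretic condition has to be imposed on the deformation of $X$.

\begin{prop}\label{prop:defo}
There are a smooth irreducible variety $T$, a point $0\in T$, and two morphisms $\pi,\pi'\colon T\to\ku$, defining families of cubics $(X_t)$ and $(X'_t)$ with $X_0=X$ and $X'_0=X'$, such that:

{\rm i)} The morphism $\pi$ is smooth, and $\kp$ extends to a family of perfect complexes $\kp_t\in\Db(X_t\times X'_t)$.

{\rm ii)} For all $t\in T$, the map $\Phi^H_{\kp_t}$ restricts to a Hodge isometry
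$$\varphi_t\colon H^n(X_t,\QQ)_\pr\congpf H^n(X'_t,\QQ)_\pr,$$
and the $\varphi_t$ form an isomorphism of local systems.
\end{prop}

\begin{proof}
By Lieblich \cite{Lieb}, the perfect complexes without negative self-extensions on the fibres of $\kx\times\kx\to\ku\times\ku$ form an Artin stack $\km$, locally of finite type over $\ku\times\ku$. By Lemma \ref{lem:Ext}, $\kp$ defines a point of $\km$. We claim that the first projection $\km\to\ku$ is smooth at this point.

Let $\tilde A\to A$ be a surjection of local Artinian $\CC$-algebras with one-dimensional kernel $\CC\cdot\epsilon$. Suppose we are given equations $f_A,f'_A$ and a complex $\kp_A$ deforming $X$, $X'$, and $\kp$ over $A$, as well as a lift $f_{\tilde A}$ of $f_A$. Choose any lift $f'_{\tilde A}$ of $f'_A$. The obstruction to lifting $\kp_A$ lies in $\Ext^2(\kp,\kp)$. By \cite{HT}, it is the product of the truncated Atiyah class with the Kodaira--Spencer class of the thickening. Replacing $f'_{\tilde A}$ by $f'_{\tilde A}+\epsilon g$ with $g\in\Sym^3V$ therefore changes the obstruction by $\kappa(g)\circ\At(\kp)$, where $\kappa(g)\in H^1(X',T_{X'})$ is the class of $g$. By Lemma \ref{lem:obs}, the obstruction vanishes for a suitable $g$. This proves the claim.

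Let $T$ be a small neighbourhood of a point $0$ over $\kp$ in a smooth atlas of $\km$. Then i) holds.

The Mukai vectors of the $\kp_t$ are restrictions of a global class, so the maps $\Phi^H_{\kp_t}$ form a morphism of local systems. As $\pi$ is dominant, Lemma \ref{lem:standard}, i) applies to some $X_t$. For this $t$, the components of $\Phi^H_{\kp_t}$ from $H^n(X_t,\QQ)_\pr$ to the lines spanned by the powers of the hyperplane class vanish. Hence they vanish for all $t$, and $\Phi^H_{\kp_t}$ restricts to the morphism of Hodge structures $\varphi_t\coloneqq\varphi_{\kp_t}$. Lemma \ref{lem:Ext}, i) now gives $\varphi_\kq\circ\varphi_\kp=\id$. So $\varphi_0$ is an isometry, and then so are all the $\varphi_t$.
\end{proof}

\section{Proofs}\label{sec:Proofs}

\subsection{Proof of Theorem \ref{thm:Veronese}}
Let $\kb$ be the open set of those quadratic complete intersections $R$ for which the squarefree monomials form a basis. Using this basis, we identify the graded vector space underlying any $R\in\kb$ with $R^\circ$. All Kronecker modules are then points of the fixed space
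$$\mathbb H\coloneqq\Hom(R^\circ_1\otimes R^\circ_{a-1},R^\circ_a).$$
The module $\mu_R$ and the map $B_{R,m}$ depend algebraically on $R\in\kb$ and $m\in\mathbb H$. Put $r\coloneqq\binom N{a+1}$.

Let $Z\subset\kb$ be the set of those $R$ for which there is a triple $(R',\alpha,\beta)$ as in the theorem such that $\alpha$ is not induced by a ring isomorphism. Since $\beta$ is determined by $\alpha$, it suffices to show that $R^\circ$ is not in the Zariski closure of $Z$. Assume that it is. By Chevalley's theorem $Z$ is constructible, so there is a sequence $R^{(\nu)}\in Z$ converging to $R^\circ$ in the classical topology.

Let $(R',\alpha,\beta)$ be such a triple for $R=R^{(\nu)}$, and let $m_\nu\coloneqq\alpha\circ\mu_{R'}$. By Lemmas \ref{lem:stable} and \ref{lem:symm}, $m_\nu$ is stable and not isomorphic to $\mu_{R^{(\nu)}}$. Moreover,
$$B_{R^{(\nu)},m_\nu}(u\otimes p)(\gamma)=\alpha(u\gamma)\cdot p=\beta\bigl(u\,\alpha^{-1}(p)\,\gamma\bigr),$$
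so this map factors through $R'_{a+1}$ and has rank at most $r$.

We may replace $m_\nu$ by an isomorphic balanced element of $\mathbb H$. After passing to a subsequence, the $m_\nu$ converge to a balanced module $m$, which satisfies $\rk B_{R^\circ,m}\leq r$ by semicontinuity. Proposition \ref{prop:rank} gives $m\cong\mu^\circ$. Applying a fixed element of $\mathbb G\coloneqq\GL(R_1^\circ)\times\GL(R^\circ_{a-1})$ to the whole sequence, we may assume that $m_\nu\to\mu^\circ$. Of course, also $\mu_{R^{(\nu)}}\to\mu^\circ$.

Choose a linear complement $\mathbb W\subset\mathbb H$ of the tangent space of the orbit $\mathbb G\cdot\mu^\circ$. The map $\mathbb G\times\mathbb W\to\mathbb H$, $(g,w)\mapsto g(\mu^\circ+w)$, is a submersion at $(1,0)$. So for large $\nu$ there are $w_\nu,w'_\nu\in\mathbb W$, tending to zero, with
$$m_\nu\cong\mu^\circ+w_\nu\quad\text{and}\quad\mu_{R^{(\nu)}}\cong\mu^\circ+w'_\nu.$$
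As the two modules are not isomorphic, $w_\nu\ne w'_\nu$. Passing to a subsequence once more, we may assume that $(w_\nu-w'_\nu)/\|w_\nu-w'_\nu\|$ converges to some $0\ne w\in\mathbb W$.

Let $\delta(R,m)$ be any minor of size $r+1$ of $B_{R,m}$. It vanishes at both $(R^{(\nu)},\mu^\circ+w_\nu)$ and $(R^{(\nu)},\mu^\circ+w'_\nu)$. Dividing the difference by $\|w_\nu-w'_\nu\|$ and passing to the limit shows that the derivative of $\delta(R^\circ,\ )$ at $\mu^\circ$ in the direction $w$ is zero. Now $B_{R^\circ,m}$ is linear in $m$, and $B\coloneqq B_{R^\circ,\mu^\circ}$ has rank exactly $r$. The vanishing of all these derivatives therefore means that $B_{R^\circ,w}(\ker B)\subset{\rm im}\,B$. By Proposition \ref{prop:rigid}, $w$ is tangent to the orbit of $\mu^\circ$. This contradicts $0\ne w\in\mathbb W$.\qed

\subsection{Proof of Theorem \ref{thm:strong}}
i) Let $T$ be as in Proposition \ref{prop:defo}. We apply Theorem \ref{thm:Veronese} with $a=3$, which is allowed because $N=3c\geq9$. The forms whose Jacobian ring lies in $\Omega$ make up an open subset of $\ku$, and it contains the Fermat cubic. As $\pi$ is dominant, its preimage $T^\circ\subset T$ is open and dense.

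Let $t\in T^\circ$, and let $R$ and $R'$ be the Jacobian rings of $X_t$ and $X'_t$. Via (\ref{eqn:Griffiths}), the Hodge isometry $\varphi_t$ gives isomorphisms $\phi_i\colon R_{3i}\congpf R'_{3i}$. Put $\lambda\coloneqq\phi_0(1)\in\CC^*$. A tangent vector of $T$ at $t$ has Kodaira--Spencer classes $\kappa\in R_3$ and $\kappa'\in R'_3$. Since the $\varphi_t$ commute with the Gauss--Manin connections, whose graded pieces are the maps (\ref{eqn:IVHS}), one has
$$\phi_1(\kappa)=\lambda\,\kappa'\quad\text{and}\quad\phi_2(\kappa p)=\kappa'\phi_1(p)\ \text{ for all }p\in R_3.$$
Every $\kappa\in R_3$ occurs, because $\pi$ is smooth. Hence the maps $\lambda^{-1}\phi_1$ and $\lambda^{-1}\phi_2$ respect the products $R_3\times R_3\to R_6$ and $R'_3\times R'_3\to R'_6$. Theorem \ref{thm:Veronese}, applied to their inverses, yields $R\cong R'$. Two forms with the same Jacobian ideal are projectively equivalent \cite[Prop.\ 1.1]{Don}. So $X_t$ and $X'_t$ are projectively equivalent for all $t\in T^\circ$.

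By Lemma \ref{lem:standard}, iii), the variety of pairs $(t,h)$ with $h(X_t)=X'_t$ is finite over $T$. Its image contains $T^\circ$, so one of its irreducible components $I$ surjects onto $T$. Over $I$, the Hodge isometries $h_*^{-1}\circ\varphi_t$ form an automorphism of a local system. By Lemma \ref{lem:standard}, i), it is a scalar at some point of $I$, and the scalar is $\pm1$. As $I$ is connected, $\varphi_t=\pm h_*$ at all of its points. A point of $I$ over $0$ provides the required $h$.

If $h$ and $h'$ are two such isomorphisms, then $h^{-1}\circ h'$ acts on $H^n(X,\QQ)_\pr$ by a sign. By Lemma \ref{lem:standard}, ii), it is the identity.
\smallskip

ii) By i), every FM-autoequivalence acts on $H^n(X,\QQ)_\pr$ as $\pm h_*$ with $h\in\Aut(X)$. Conversely, automorphisms of $X$ preserve $\ka_X$, and the shift $[1]$ acts by $-1$. The group $\Aut(X)\times\{\pm1\}$ acts faithfully by Lemma \ref{lem:standard}, ii).
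\smallskip

iii) Let $v$ be the Mukai vector of a spherical object. The associated spherical twist is a FM-autoequivalence of $\ka_X$, which acts on $H^n(X,\QQ)_\pr$ by $y\mapsto y-\langle v,y\rangle v$. Here $\langle\ ,\ \rangle$ is the Mukai pairing. As $v$ is a sum of Hodge classes, the twist acts trivially on $\mathsf H_0(X)$ and $\mathsf H_1(X)$. By i) and Lemma \ref{lem:standard}, ii), it acts trivially on all of $H^n(X,\QQ)_\pr$. So $v$ is orthogonal to the primitive cohomology, which is the assertion.\qed

\subsection{Proof of Theorem \ref{thm:Torelli}}
An isomorphism $X\cong X'$ respects $\ko(1)$ and so induces a FM-equivalence. Conversely, let $\kp$ be the kernel of a FM-equivalence over $k$.

That $\kp$ is such a kernel means that its transform annihilates ${}^\perp\!\ka_X$ and takes values in $\ka_{X'}$, and that the unit and the counit of adjunction are isomorphisms on these two components. Each condition is the vanishing of a complex whose formation commutes with field extensions. We may therefore replace $k$ by a finitely generated subfield over which $X$, $X'$, and $\kp$ are defined, embed this field in $\CC$, and apply Theorem \ref{thm:strong} to $\kp_\CC$.

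We obtain a unique $h\in\PGL_N(\CC)$ with $h(X_\CC)=X'_\CC$ and $h_*=\pm\varphi_\kp$ on primitive cohomology. This identity can be read in algebraic de Rham cohomology. There $\varphi_\kp$ is defined over $k$, being induced by the algebraic cycle $\ch_n(\kp)$. So the conjugate of $h$ under any element of $\Aut(\CC/k)$ satisfies the same conditions and, by uniqueness, equals $h$. Hence $h\in\PGL_N(k)$.\qed

\end{document}
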